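\documentclass[letterpaper,leqno,11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[height=9.6in,width=5.95in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[A line ensemble for Airy$_1$ and the KPZ fixed point]{A line ensemble for the Airy$_1$ process\\ and the KPZ fixed point}
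\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Airy$_1$ process is the top curve of a stationary line ensemble which has an explicit Brownian Gibbs property and whose one-point marginal is the GOE Airy point process. Neighbouring curves touch at isolated points, and if these contacts are read as crossings then no two paths meet twice. We compute the density of contacts exactly in terms of the GOE gap distributions. The KPZ fixed point with general initial data is the top curve of an ensemble with the same Gibbs property. The role of Dyson's Brownian motion is played by a system of Brownian particles, any two of which may cross only once, whose drift is given by degrees of Schubert varieties. We obtain this system by extending Pitman's theorem to Brownian motion started inside the Weyl chamber.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

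\subsection{General background}

The Airy$_2$ process \cite{PrS} describes curved interfaces in the KPZ universality class. It is the edge limit of the top particle in Dyson's Brownian motion for the Gaussian Unitary Ensemble. Keeping the lower particles one obtains the Airy line ensemble, which, after subtracting a parabola, is invariant under resampling by non-intersecting Brownian bridges \cite{CH}. Much of the probabilistic theory of the class rests on this Gibbs property, including the construction of the directed landscape \cite{DOV}.

Flat interfaces are described by the Airy$_1$ process $\mathcal A_1$ \cite{Sas,BFPS}, and the search for a similar picture is as old as the process. Ferrari \cite{Fer} built a multilayer version of flat polynuclear growth and proved that, above one point, its layers converge to the edge of the Gaussian Orthogonal Ensemble (GOE). This suggested that $\mathcal A_1$ comes from Dyson's Brownian motion for the GOE. The conjecture was refuted numerically in \cite{BFP}, and the covariance of $\mathcal A_1$ is now known to decay superexponentially \cite{BBF}. The usual Brownian Gibbs property is not possible either, because the top curve of such an ensemble dominates a Brownian bridge on every interval and so cannot be stationary.

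Quastel and Remenik \cite{QR} proved continuity and local Brownian behavior of $\mathcal A_1$ from Fredholm determinants. They pointed out that no line ensemble, and no analogue of the construction from Dyson's Brownian motion, was available. Their formulas were later extended to the KPZ fixed point with general initial data \cite{MQR}. Its Brownian regularity has been studied through variational problems in the narrow wedge ensemble \cite{Ham,SV,TS}, and this has led to mutual absolute continuity with Brownian motion. These works compare the profile with Brownian motion, but they do not give it a Gibbs property of its own.

In this article we supply both the line ensemble and the particle system, for $\mathcal A_1$ and for general initial data. The rule that paths never meet has to be replaced by the rule that \emph{any two paths meet at most once}.

\subsection{Statement of the results}

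Let $\W_n=\{\lambda\in\rr^n:\lambda_1>\dots>\lambda_n\}$. We write $\alpha_i$ both for the vector $e_i-e_{i+1}$ and for the function $\alpha_i(\lambda)=\lambda_i-\lambda_{i+1}$. The \emph{wall} $\partial_i\W_n$ is the set where $\alpha_i=0$ and $\alpha_j>0$ for $j\ne i$, equipped with Lebesgue measure in its $n-1$ distinct coordinates. Let $s_i\in\Sym_n$ be the transposition of $i$ and $i+1$, and let $\ell(w)$ be the number of inversions of $w\in\Sym_n$. A word $\bi=(i_1,\dots,i_\ell)$ is a \emph{reduced word} for $w$ if $w=s_{i_1}\cdots s_{i_\ell}$ and $\ell=\ell(w)$.

Consider a continuous path on $[a,b]$ which lies in $\W_n$ except at finitely many \emph{contact times} $a<t_1<\dots<t_\ell<b$, when it lies on walls with indices $i_1,\dots,i_\ell$. We call the path \emph{reduced, with permutation $w$}, if these indices form a reduced word for $w$. A \emph{strand} follows one coordinate of the path, and switches to the other coordinate involved at each contact it encounters. The word is reduced exactly when no two strands meet twice.

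Let $p_t(\lambda,\mu)=\det[(2\pi t)^{-1/2}e^{-(\lambda_i-\mu_j)^2/2t}]$ be the Karlin--McGregor kernel on $\W_n$. If an argument lies on $\partial_i\W_n$, we define $p_t$ by dividing by $\alpha_i$ of that argument and taking the limit from $\W_n$. The result is positive. Let $\BB^{s,t}_{\lambda,\mu}$ be the law of $n$ non-intersecting Brownian bridges from $\lambda$ at time $s$ to $\mu$ at time $t$. It depends continuously on $\lambda,\mu\in\overline\W_n$. For $\lambda,\mu\in\W_n$ and $w\in\Sym_n$ define a measure on paths on $[a,b]$ by
\begin{equation}\label{eq:Q}
\Q^w_{\lambda,\mu}=\sum_{\bi}\int\prod_{m=0}^{\ell}p_{t_{m+1}-t_m}(z_m,z_{m+1})\;
\BB^{t_0,t_1}_{z_0,z_1}\otimes\dots\otimes\BB^{t_\ell,t_{\ell+1}}_{z_\ell,z_{\ell+1}}\prod_{m=1}^\ell dt_m\,dz_m .
\end{equation}
The sum is over reduced words for $w$, and $\otimes$ denotes concatenation of independent pieces. The integral is over $a=t_0<\dots<t_{\ell+1}=b$ and $z_m\in\partial_{i_m}\W_n$, with $z_0=\lambda$ and $z_{\ell+1}=\mu$. The measure is finite (Lemma \ref{lem:bridge}), and we call its normalization the \emph{$w$-bridge} from $\lambda$ to $\mu$. Other diffusion coefficients are obtained by scaling. For the identity $w=e$ we recover non-intersecting bridges.

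\begin{defn}\label{def:gibbs}
Random continuous curves $\fh_1\ge\fh_2\ge\cdots$ have the \emph{contact Gibbs property} if the following hold.
\begin{enumerate}[label=(G\arabic*)]
\item For each fixed $x$, almost surely $\fh_1(x)>\fh_2(x)>\cdots$.
\item Fix $k$ and $a<b$, and let $E_k[a,b]=\{\fh_k>\fh_{k+1}\text{ on }[a,b]\}$. On this event the path $(\fh_1,\dots,\fh_k)|_{[a,b]}$ is almost surely reduced. Given the event, the permutation $w$ of the path, and the ensemble outside $\{1,\dots,k\}\times(a,b)$, the path is a $w$-bridge between its endpoints conditioned to stay strictly above $\fh_{k+1}$.
\end{enumerate}
\end{defn}

For $\by=(y_1\le\dots\le y_k)$ let $\cS(\by;x)$ be the maximal total length of $k$ disjoint paths in the directed landscape from $(y_1,0),\dots,(y_k,0)$ to $(x,1)$. This is the extended Airy sheet of Dauvergne and Zhang \cite{DZ}. We take initial data as in \cite{MQR}: $\ff:\rr\to[-\infty,\infty)$ is upper semicontinuous, not identically $-\infty$, and $\ff(y)\le C(1+|y|)$ for some $C$. Put $F_0=0$ and
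\begin{equation}\label{eq:h}
F_k(x)=\sup_{y_1\le\dots\le y_k}\Big\{\sum_{i=1}^k\ff(y_i)+\cS(\by;x)\Big\},\qquad \fh_k=F_k-F_{k-1}.
\end{equation}
The top curve $\fh_1$ is the KPZ fixed point at time one started from $\ff$ \cite{NQR}. For a narrow wedge, $\fh$ is the parabolic Airy line ensemble \cite{DZ}.

\begin{thm}\label{thm:gibbs}
For every such $\ff$, the curves $\fh_k$ are continuous and ordered, and they have the contact Gibbs property with diffusion coefficient $2$. Almost surely no three curves meet at a point, each set $\{x:\fh_k(x)=\fh_{k+1}(x)\}$ is locally finite, and no two distinct strands meet twice.
\end{thm}

Here a strand is followed through finitely many contacts. We will also see that, almost surely, every $(k,x)$ lies in a box $\{1,\dots,m\}\times(a,b)$ with rational $a,b$ for which $E_m[a,b]$ holds. Thus (G2) describes the ensemble near every point.

For $\ff=0$ the ensemble is stationary, and $\fh_1(x)$ has the law of $2^{1/3}\mathcal A_1(2^{-2/3}x)$ as a process \cite{MQR}. We call it the \emph{Airy$_1$ line ensemble}. Let $a_1>a_2>\cdots$ be the GOE Airy point process, normalized so that $a_1$ has the Tracy--Widom distribution $F_{\rm GOE}$.

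\begin{thm}\label{thm:flat}
Let $\ff=0$.
\begin{enumerate}[label=(\alph*)]
\item For each $x$, the sequence $(2^{2/3}\fh_k(x))_{k\ge1}$ has the law of $(a_k)_{k\ge1}$.
\item For each $k$, almost surely $\fh_k$ and $\fh_{k+1}$ touch infinitely often. The expected number of their contacts per unit length is
\begin{equation}\label{eq:rho}
\rho_k=2^{7/3}\lim_{\ep\to0}\ep^{-2}\,\pp(a_k-a_{k+1}<\ep)\in(0,\infty).
\end{equation}
\end{enumerate}
\end{thm}

\begin{rem}\mbox{}
\begin{enumerate}[label=\arabic*.]
\item Between contacts the curves repel as GUE eigenvalues do, for which a gap below $\ep$ has probability of order $\ep^3$. The GOE order $\ep^2$ comes entirely from the contacts. This is how GOE statistics can hold at every point without GOE dynamics.
\item We have $\fh_1(x)=\fh_2(x)$ exactly when two disjoint geodesics join the line $\rr\times\{0\}$ to $(x,1)$. So $\rho_1$ is the density of such points in the directed landscape.
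\end{enumerate}
\end{rem}

We turn to the particle system. Define polynomials $D_w$, $w\in\Sym_n$, by $D_e=1$ and
\begin{equation}\label{eq:D}
D_{ws_i}(\lambda)=\int_0^{\alpha_i(\lambda)}D_w(\lambda-r\alpha_i)\,dr\qquad\text{if }\ell(ws_i)>\ell(w).
\end{equation}
The definition is consistent, and $\ell(w)!\,D_w(\lambda)$ is the degree of the Schubert variety of $w$ in the embedding of weight $\lambda$ \cite{PoS}. For the longest permutation $w_0$ one gets a multiple of $\Delta(\lambda)=\prod_{i<j}(\lambda_i-\lambda_j)$.

The Pitman transforms of a path $f$ in $\rr^n$ are
\begin{equation}\label{eq:P}
P_if(t)=f(t)+\alpha_i\sup_{s\le t}\big(f_{i+1}(s)-f_i(s)\big)^+,\qquad P_\bi=P_{i_\ell}\cdots P_{i_1}.
\end{equation}
Let $B$ be a standard Brownian motion in $\rr^n$, let $\bi$ be a reduced word for $w_0$, and put $\Lambda=P_\bi(\lambda+B)$ for $\lambda\in\overline\W_n$. This path stays in $\overline\W_n$ and does not depend on $\bi$ \cite{BBO1}. For $\lambda=0$ it is Dyson's Brownian motion \cite{OY2,BJ}. We identify it for $\lambda$ inside the chamber.

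\begin{thm}\label{thm:pitman}
Let $\lambda\in\W_n$. For each $t>0$ the law of $\Lambda|_{[0,t]}$ is
\begin{equation}\label{eq:law}
\sum_{w\in\Sym_n}\int_{\W_n}d\mu\,D_w(\mu)\,\Q^w_{\lambda,\mu}.
\end{equation}
In particular the strands $X_1,\dots,X_n$ of $\Lambda$, labelled so that $X(0)=\lambda$, meet pairwise at most once. The process $X$ is Markov, and between crossings it solves
\[dX=d\widetilde B+\nabla\log D(X)\,dt,\]
where $\widetilde B$ is a Brownian motion and $D(X)=D_w(X_{w(1)},\dots,X_{w(n)})$ when $X_{w(1)}>\dots>X_{w(n)}$.
\end{thm}

The particles start as independent Brownian motions, and once all pairs have crossed they follow Dyson's equation. The last theorem shows, in particular, that equally spaced particles converge at the edge to the Airy$_1$ line ensemble.

\begin{thm}\label{thm:edge}
Let $\ff$ be Lipschitz. For large integers $T$ take $n=2T$ and $\lambda_j=-j+T^{1/3}\ff\big((j-T)/(2T^{2/3})\big)$. Put
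\[\fh^T_k(x)=T^{-1/3}\big(\Lambda_k(t)-t\big),\qquad t=T+2T^{2/3}x.\]
Then $\fh^T\to\fh$ in law as $T\to\infty$, locally uniformly in $(k,x)$.
\end{thm}

The proof of Theorem \ref{thm:pitman} combines the continuous crystals of Biane, Bougerol and O'Connell \cite{BBO2} with the Brownian Burke property \cite{OY1}. It was suggested by three discrete facts. The tensor product of a highest weight vector with a crystal splits into Demazure crystals \cite{LLM,Jos}. Last passage percolation in staircases is governed by Demazure characters \cite{Las,AGL}. These characters have lattice models in which two colors cross at most once \cite{BBBG}. For the top curve alone, limits like that in Theorem \ref{thm:edge} are known for reflected Brownian motions \cite{FSW,NQR}. Theorem \ref{thm:flat}(a) is the counterpart in the directed landscape of the theorem of \cite{Fer}. We derive it by extending to all eigenvalues an identity of \cite{NR,FW} for the largest one.

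\section{Pitman's theorem inside the Weyl chamber}\label{sec:pitman}

In this section $\W=\W_n$. Paths start from the origin at time $-1$. We complete $\lambda+B$ by the segment from $0$ to $\lambda$, which does not affect \eqref{eq:P}. A path is \emph{dominant} if it stays in $\overline\W$. Given a word $\bi$, write $f^0=f$ and $f^m=P_{i_m}f^{m-1}=f^{m-1}+a_m\alpha_{i_m}$, and define the \emph{queues}
\begin{equation}\label{eq:q}
q_m=\alpha_{i_m}(f^{m-1})+a_m=\alpha_{i_m}\Big(f^\ell-\sum_{r>m}a_r\alpha_{i_r}\Big)-a_m\ge0.
\end{equation}
For a given value of $f^\ell$, the map $a\mapsto q$ is affine and preserves volume. We use the following facts, in which $\bi$ is a reduced word for $w$.
\begin{enumerate}[label=(P\arabic*)]
\item There is a convex polyhedral cone $C_\bi\subset\rr_+^\ell$ with the following property \cite[Section 4]{BBO2}. Let $\eta$ be any dominant path ending at $\lambda$. As $f$ ranges over the paths with $P_\bi f=\eta$, the terminal value of $a$ ranges over all points of $C_\bi$ which satisfy the inequalities \eqref{eq:q} with $f^\ell=\lambda$. We denote the corresponding set of values of $q$ by $K_\bi(\lambda)$.
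\item The volume of $K_\bi(\lambda)$ is $D_w(\lambda)$. Indeed, in the coordinates $a$ it is the string polytope, whose lattice points count the dimension of a Demazure module \cite{Lit,BBO2}, and $D_w$ is the leading term of that dimension \cite{PoS}.
\item $D_w$ is a non-zero harmonic polynomial, with non-negative coefficients in the variables $\alpha_j(\lambda)$ \cite[Sections 4--6]{PoS}.
\end{enumerate}
When $D_w(\lambda)>0$, let $\nu_\bi^\lambda$ be the uniform probability measure on $K_\bi(\lambda)$.

\begin{lem}\label{lem:wall}
The measure $\nu_\bi^\lambda$ is weakly continuous on $\{\lambda\in\overline\W:D_w(\lambda)>0\}$. Let $z\in\partial_i\W$. If $\ell(ws_i)<\ell(w)$ then $D_w(z)=0$. Otherwise $D_w(z)>0$, and as $\lambda\to z$ in $\W$,
\[D_{ws_i}(\lambda)/\alpha_i(\lambda)\to D_w(z),\qquad \nu^\lambda_{(\bi,i)}\to\nu^z_\bi\otimes\delta_0 .\]
\end{lem}

\begin{proof}
The vanishing and the first limit follow from \eqref{eq:D}. Suppose $\ell(ws_i)>\ell(w)$ and $D_w(z)=0$. By (P3), $\alpha_i$ divides $D_w$. Then $\alpha_i^2$ divides $D_{ws_i}$, which is impossible for a non-zero harmonic polynomial.

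Consider a set defined by finitely many affine inequalities with fixed non-zero linear parts. If the constant terms converge, its indicator converges almost everywhere. In the coordinates $a$, this gives the continuity of $\nu_\bi^\lambda$. For the last limit, slice the polytope of $(\bi,i)$ at $a_{\ell+1}=r\in[0,\alpha_i(\lambda)]$. The inequalities which do not involve $a_1,\dots,a_\ell$ hold automatically, because $C_{(\bi,i)}\subset\rr_+^{\ell+1}$ has non-empty interior. The others have constant terms which are linear in $(r,\lambda)$. At $(0,z)$ they define the polytope of $\bi$, since $a_{\ell+1}=0$ means that the last transform acts trivially. Hence all slices converge to that polytope, while $q_{\ell+1}=\alpha_i(\lambda)-r\to0$.
\end{proof}

Let $\beta$ and $\gamma$ be the increments of $f$ and $P_\bi f$ after time $0$. For $s\ge0$, $q_m(s)$ is the Skorokhod reflection at zero of $q_m(0)+\alpha_{i_m}(f^{m-1}(s)-f^{m-1}(0))$, with pushing term $a_m(s)-a_m(0)$. This recursion makes sense for every $q(0)\in\rr_+^\ell$, and defines a continuous map
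\[\Psi_t:\big(q(0),\beta|_{[0,t]}\big)\mapsto\big(q(t),\gamma|_{[0,t]}\big).\]
The next lemma is a form of the Burke property.

\begin{lem}\label{lem:burke}
For any word, $\Psi_t$ is injective and preserves the product of Lebesgue measure on $\rr_+^\ell$ and Wiener measure.
\end{lem}

\begin{proof}
By composition it is enough to treat one letter $i$. The component of $\beta$ orthogonal to $\alpha_i$ is unchanged. If $L$ is the pushing term, then $q=q(0)+\alpha_i(\beta)+L$ and $\alpha_i(\gamma)=\alpha_i(\beta)+2L$. Therefore
\[q(t-s)=q(t)+\alpha_i\big(\gamma(t-s)-\gamma(t)\big)+\big(L(t)-L(t-s)\big).\]
This is the Skorokhod decomposition of the reversed queue. So $(q(t),\gamma)$ determines $q$ and $L$, and hence $(q(0),\beta)$. Under the product measure, $q$ is a reflected Brownian motion started from Lebesgue measure, and $L$ is a multiple of its local time at zero. This process is reversible, so the starting point and driving path of the reversed queue again have the product law.
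\end{proof}

\begin{prop}\label{prop:step}
Let $\bi$ be a reduced word for $w$, and let $\beta$ be a Brownian motion independent of $q(0)$. Assume one of the following:
\begin{enumerate}[label=(\alph*)]
\item $\lambda\in\W$, $q(0)$ has law $\nu_\bi^\lambda$, and $c=D_w(\lambda)$;
\item $\bi=(\bi',i)$, $\lambda\in\partial_i\W$, $q(0)$ has law $\nu_{\bi'}^\lambda\otimes\delta_0$, and $c=D_{ws_i}(\lambda)$.
\end{enumerate}
Let $Y=\lambda+\gamma$ and $\zeta=\inf\{t>0:Y(t)\notin\W\}$. Then $\zeta>0$ almost surely, and
\begin{align}
\pp\big(\zeta>t,\ (Y|_{[0,t]},q(t))\in\cdot\,\big)&=\frac1c\int_\W d\mu\,p_t(\lambda,\mu)D_w(\mu)\,\BB^{0,t}_{\lambda,\mu}\times\nu_\bi^\mu,\label{eq:alive}\\
\pp\big(\zeta\in dt,\ (Y|_{[0,t]},q(t))\in\cdot\,\big)&=\frac{dt}c\sum_j\int_{\partial_j\W}dz\,p_t(\lambda,z)D_w(z)\,\BB^{0,t}_{\lambda,z}\times\nu_\bi^z.\label{eq:exit}
\end{align}
\end{prop}

\begin{proof}
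Consider (a). We claim that for any $(q(0),\beta)$ with $\zeta>t$,
\begin{equation}\label{eq:iff}
q(0)\in K_\bi(\lambda)\iff q(t)\in K_\bi(Y(t)).
\end{equation}
Let $\eta$ be the dominant path made of the segment to $\lambda$ followed by $Y|_{[0,t]}$. If $q(0)\in K_\bi(\lambda)$, then (P1) gives a path on $[-1,0]$ with transform $\eta|_{[-1,0]}$ and terminal queues $q(0)$. Continuing it by $\beta$ we get a path with transform $\eta$, so $q(t)\in K_\bi(Y(t))$. Conversely, if $q(t)\in K_\bi(Y(t))$, then (P1) gives a path on $[-1,t]$ with transform $\eta$ and terminal queues $q(t)$. Its queues at time $0$ lie in $K_\bi(\lambda)$, and they equal $q(0)$ because $\Psi_t$ is injective. This proves \eqref{eq:iff}. Formula \eqref{eq:alive} now follows from Lemma \ref{lem:burke} and (P2).

The law of a continuous path stopped at $\zeta$ is determined by the laws of $Y|_{[0,t]}$ on the events $\{\zeta>t\}$. So the stopped path $Y$ is the Doob transform, by the harmonic polynomial $D_w$, of Brownian motion stopped on $\partial\W$. Brownian motion exits through a wall, at a time and place with density $p_t(\lambda,z)$, and given these it is a bridge. This proves \eqref{eq:exit} for the path.

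By \eqref{eq:alive}, if $\sigma$ is a stopping time of $Y$ with countably many values, then on $\{\sigma<\zeta\}$ the law of $q(\sigma)$ given $Y|_{[0,\sigma]}$ is $\nu_\bi^{Y(\sigma)}$. Since $Y$ is continuous, there are such times $\sigma_r\to\zeta\wedge t$ with $\pp(\sigma_r<\zeta)\to1$. As $q$ is continuous and $D_w(Y(\zeta\wedge t))>0$ almost surely, Lemma \ref{lem:wall} lets us pass to the limit. This completes \eqref{eq:exit}.

For (b), let $m_t$ be the right side of \eqref{eq:alive}, and apply (a) at points $\lambda'\to\lambda$. By Lemma \ref{lem:wall} and the continuity of $\Psi_t$, the laws of $(Y|_{[0,t]},q(t))$ converge to the law in case (b). The right sides of \eqref{eq:alive} converge weakly to $m_t$, by Lemma \ref{lem:wall} and dominated convergence. Hence the law in case (b) dominates $m_t$.

The process started at $\lambda'$ never exits through $\partial_i\W$, where $D_w=0$. The other walls are at a distance bounded below, and $\sup_{[0,t]}|\gamma|\le C\sup_{[0,t]}|\beta|$. It follows that the total mass $|m_\delta|$ tends to $1$ as $\delta\to0$. Since $m_\delta$ is carried by $\{\zeta>\delta\}$, we get $\zeta>0$. Finally, run the process on from $m_\delta$ using (a) and the Chapman--Kolmogorov equation for $p$. This gives \eqref{eq:alive} and \eqref{eq:exit} for $t>\delta$, up to an error of mass at most $1-|m_\delta|$. Let $\delta\to0$.
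\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pitman}]
Let $f=\lambda+B$. Any reduced word $\bi$ can be extended to one for $w_0$, and Pitman transforms fix dominant paths. Hence
\begin{equation}\label{eq:dom}
\Lambda=P_\bi f\quad\text{for as long as $P_\bi f$ is dominant.}
\end{equation}
We argue by induction on the contacts, starting from Proposition \ref{prop:step}(a) for the empty word. Suppose that $\Lambda=P_\bi f$ up to a contact time $\tau$, where the earlier contacts form the reduced word $\bi$ for $w$. Suppose also that $z=\Lambda(\tau)\in\partial_i\W$ satisfies $D_w(z)>0$, and that $q(\tau)$ has law $\nu_\bi^z$ given $\Lambda|_{[0,\tau]}$. By Lemma \ref{lem:wall} the word $(\bi,i)$ is reduced. Its last transform acts trivially up to time $\tau$, and its last queue is zero at that time. By the strong Markov property of $B$ and \eqref{eq:dom}, Proposition \ref{prop:step}(b) describes $\Lambda$ until its next contact. If there is one, \eqref{eq:exit} restores the hypothesis.

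There are at most $\binom n2$ steps. The factor $D_w(z)$ at the end of each step cancels the constant $c$ of the next, and we are left with \eqref{eq:law}.

Cutting the paths in \eqref{eq:Q} at a fixed intermediate time gives
\begin{equation}\label{eq:cut}
\Q^w_{\lambda,\mu}=\sum_{\substack{vu=w\\ \ell(v)+\ell(u)=\ell(w)}}\int_\W d\kappa\;\Q^v_{\lambda,\kappa}\otimes\Q^u_{\kappa,\mu}.
\end{equation}
So the future depends on the past only through the current position and permutation. These are encoded by $X$, since $\Lambda_r=X_{w(r)}$. Between contacts $\Lambda$ is the Doob transform of Brownian motion by $D_w$, which gives the stochastic differential equation.
\end{proof}

\section{The edge limit}\label{sec:edge}

Let $B_1,B_2,\dots$ be independent two-sided Brownian motions. In Brownian last passage percolation a path moves forward in time, jumps from line $j+1$ to line $j$, and collects the increments of the lines it visits. We write $B[U\to V]$ for the maximal weight of a family of paths from the points $U$ to the points $V$ which are disjoint apart from their jump times and endpoints. The symbol $u^k$ denotes $k$ copies of $u$. Greene's formula for the Pitman transform \cite{BBO1}, \cite[Section 4]{DOV} gives
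\begin{equation}\label{eq:greene}
\sum_{i=1}^k\Lambda_i(t)=\max_{j_1<\dots<j_k\le n}\Big\{\sum_{i=1}^k\lambda_{j_i}+B\big[(0,j_i)_{i\le k}\to(t,1)^k\big]\Big\}.
\end{equation}
Indeed, as $\lambda$ is decreasing, the best way to reach the lines $j_i$ along the initial segment is to jump to them at once.

We use the following properties of the sheet, from \cite{DOV,DZ}, and of the parabolic Airy line ensemble $\cB$, from \cite{CH,DV}.
\begin{enumerate}[label=(S\arabic*)]
\item $\cS$ is continuous, and its law is invariant under a common shift of all arguments. For each $K$ we have $\cS(y;x)\le C-y^2/2$ for $y\in\rr$ and $|x|\le K$, where the random constant $C$ has all moments.
\item $\cS(\by;x)\le\cS(\by';x)+\cS(\by'';x)$ if the coordinates of $\by$ are split into $\by'$ and $\by''$. For $x\le x'$, the difference $\cS(\by;x')-\cS(\by;x)$ is non-decreasing in $\by$. Both statements hold also for Brownian last passage values.
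\item If either $x$ or $y$ is fixed, then $\cS(y^k;x)=\sum_{i\le k}\cB_i(y-x)$ for all $k$ and all values of the other variable, with $\cB$ a parabolic Airy line ensemble. For fixed $x$, $\cS(\by;x)-\cS(y_1^k;x)$ is a function of the increments of $\cB_1,\dots,\cB_k$ on $[y_1-x,y_k-x]$.
\item $\cB$ has the Brownian Gibbs property. Almost surely $i^{-2/3}\cB_i(x)\to-(3\pi/2)^{2/3}$ locally uniformly. For fixed $i$ the process $\cB_i(x)+x^2$ is stationary with all moments, and $\delta^{-1/2}$ times its oscillation on $[0,\delta]$ has moments bounded uniformly in $\delta\le1$.
\end{enumerate}
By (S1) and (S2), for $|x|\le K$ the supremum in \eqref{eq:h} may be restricted to a random compact set. So $F_k$ is finite and continuous.

We also need two bounds from \cite[Section 2]{DOV}. First, $B[(0,m)\to(m,1)]=2m+O(m^{1/3})$ in $L^1$. Second, there are constants $b,c,C>0$ such that, for each $m$ and $u>0$, with probability at least $1-Ce^{-cu^{3/2}}$,
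\begin{equation}\label{eq:env}
B[(0,m)\to(z,1)]\le2\sqrt{mz}+\sqrt z\,m^{-1/6}\big[u+b\log^{2/3}(1+m^{1/3}|\log z|)\big]\quad\text{for all }z>0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:edge}]
Fix $k$ and $K$, let $|x|\le K$, and put $F_k^T=\sum_{i\le k}\fh_i^T$. The paths in \eqref{eq:greene} start on different lines, and we will compare them with paths which start on a common line. Let $M=\lfloor T^{7/10}\rfloor$, $N=T-M$ and $y(z)=(z-M)/(2T^{2/3})$. For $z_1\le\dots\le z_k\le t$ and $y_i=y(z_i)$ define
\begin{align*}
\cS^T(\by;x)&=T^{-1/3}\Big(B[(\bz,N)\to(t,1)^k]-\sum_i(t-z_i+N)\Big),\\
G_k^T(x)&=\sup_{\by}\Big\{\sum_i\ff(y_i)+\cS^T(\by;x)\Big\}.
\end{align*}
Since $N/T\to1$, \cite[Theorem 1.2]{DZ} says that $\cS^T\to\cS$ in law, locally uniformly and jointly in $k$.

\emph{Step 1: $G_k^T\to F_k$.} Fix $x$, and write $t-z=Nr$ and $v=N^{1/3}|\sqrt r-1|$. After time reversal and scaling, \eqref{eq:env} bounds $(T/N)^{1/3}\cS^T(y;x)$ by $-v^2+C_T(1+v)^{3/2}$ for all $y$. Here and below $C_T$ denotes a tight sequence of random constants. Hence
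\begin{equation}\label{eq:decay}
\cS^T(y;x)\le C_T-c\min(y^2,T^{1/3}|y|).
\end{equation}
By (S2), $\cS^T(y;x)\le\cS^T(y;\pm K)+\cS^T(0;x)-\cS^T(0;\pm K)$, where $\pm$ is the sign of $y$. So \eqref{eq:decay} holds uniformly in $|x|\le K$. By subadditivity the maximizers in $G_k^T$ are tight. Therefore $G^T_k\to F_k$ in law, uniformly on $[-K,K]$, jointly in $k$ and with $\cS^T$.

\emph{Step 2: the upper bound.} Use \eqref{eq:env} with $u=\log T$ and a union bound over $m$. With probability tending to one, for all $m\le2T$ and $0\le z\le2T$, both $B[(0,m)\to(z,1)]$ and $B[(0,N+m)\to(z,N+1)]$ are at most
\begin{equation}\label{eq:all}
2\sqrt{mz}+(1+\sqrt z)m^{-1/6}\log^2T\le z+m-\tfrac12d^2+3m^{1/3}\log^4T,
\end{equation}
where $d=|\sqrt z-\sqrt m|$. Writing $\xi_j=(j-T)/(2T^{2/3})$, we deduce that
\[T^{-1/3}\big(\lambda_j+B[(0,j)\to(t,1)]-t\big)\le\ff(\xi_j)-\tfrac14(\xi_j-x)^2+4\log^4T.\]
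This is at most $C\log^4T$ for all $j$, and at most $-cT^{1/15}$ if $|j-T|\ge M$. So the terms of \eqref{eq:greene} with some $|j_i-T|\ge M$ tend uniformly to $-\infty$ after rescaling.

The remaining indices are $j=N+m$ with $0<m<2M$, and $\xi_j=y(m)$. Let $L$ be the Lipschitz constant of $\ff$. For large $T$,
\[T^{1/3}|\ff(y(m))-\ff(y(z))|\le\tfrac L2T^{-1/3}d\,(2\sqrt m+d)\le\tfrac12d^2+L^2mT^{-2/3}.\]
Together with \eqref{eq:all} this gives, uniformly in $j$ and $z$,
\[\lambda_j+B[(0,j)\to(z,N+1)]\le z-N+T^{1/3}\big(\ff(y(z))+o(1)\big).\]
Cut the paths in \eqref{eq:greene} at the times $z_i$ when they reach line $N$, and bound their first pieces separately. We get $F_k^T\le G_k^T+o(1)$ on $[-K,K]$, with probability tending to one.

\emph{Step 3: the lower bound.} Fix $y_1<\dots<y_k$. Let $\kappa=\lfloor T^{3/5}\rfloor$ and choose multiples $z_i$ of $\kappa$ with $y(z_i)\to y_i$. Join $(0,N+z_i)$ to $(z_i,N+1)$ by concatenating optimal paths across $z_i/\kappa$ consecutive blocks, each with $\kappa$ lines and duration $\kappa$. These $k$ paths are disjoint. The $i$th has weight $2z_i$, up to an error of order $M\kappa^{-2/3}=O(T^{3/10})$ in $L^1$. Continuing optimally from line $N$, we get
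\[F_k^T(x)\ge\sum_i\ff(y_i)+\cS^T(\by;x)-o(1)\]
in probability, uniformly in $|x|\le K$. Now maximize over a finite set of vectors $\by$. The right side converges, jointly with $G_k^T$, to the corresponding maximum in \eqref{eq:h}. That maximum increases uniformly to $F_k$ as the finite set increases to a dense one. Hence $F_k^T-G_k^T\to0$ uniformly in probability, and the theorem follows from Step 1.
\end{proof}

\section{Proof of the Gibbs property}\label{sec:gibbs}

\begin{lem}\label{lem:bridge}
\mbox{}
\begin{enumerate}[label=(\alph*)]
\item $\Q^w_{\lambda,\mu}$ is finite, non-zero and weakly continuous in $(\lambda,\mu)\in\W_n^2$.
\item Let $w=(w',w'')\in\Sym_k\times\Sym_{n-k}$, and split $\lambda$ and $\mu$ accordingly. Then $\Q^w_{\lambda,\mu}$ is the restriction of $\Q^{w'}_{\lambda',\mu'}\times\Q^{w''}_{\lambda'',\mu''}$ to the paths with $\omega_k>\omega_{k+1}$ throughout.
\item For $\lambda\in\W_n$, the ensemble $\Lambda$ on $[0,\infty)$ has the contact Gibbs property.
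\end{enumerate}
\end{lem}

\begin{proof}
(a) The case $w=e$ is clear. For $z$ on a wall, $p_t(z,\mu)=p_t(\mu,z)$, extended by zero to $t\le0$, is a non-negative solution of the heat equation in $(t,\mu)\in\rr\times\W_n$. By the parabolic Harnack inequality, $p_t(z,\mu)\le Cp_{t+1}(z,\mu_0)$ for $\mu$ in a compact subset of $\W_n$ and fixed $\mu_0\in\W_n$, with $C$ independent of $t$ and $z$. So, locally uniformly in $(\lambda,\mu)$, the density in \eqref{eq:Q} is bounded by a multiple of the density for fixed endpoints $\lambda_0,\mu_0$ on $[a-1,b+1]$. The latter is integrable for almost every $\mu_0$, because \eqref{eq:law} is a probability measure. Dominated convergence gives the claim.

(b) Let $\bi$ be a reduced word for the longest element of $\Sym_k\times\Sym_{n-k}$. Then $P_\bi(\lambda+B)$ is a pair $(\Lambda',\Lambda'')$ of independent processes as in Theorem \ref{thm:pitman}, of dimensions $k$ and $n-k$. By \eqref{eq:dom} it equals $\Lambda$ up to and including the first time at which $\Lambda'_k=\Lambda''_1$. Also $D_w=D_{w'}D_{w''}$ by \eqref{eq:D}. Comparing the formulas \eqref{eq:law} gives the claim for almost every $\mu$. It extends to all $\mu$ by (a), on testing against bounded continuous functions which vanish outside the open set $\{\omega_k>\omega_{k+1}\}$.

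(c) Property (G1) is clear from \eqref{eq:law}. Apply \eqref{eq:cut} at times $a$ and $b$. Given $\Lambda$ outside $(a,b)$ and the permutation $w$ of $\Lambda|_{[a,b]}$, this path is a $w$-bridge. The event $E_k[a,b]$ says that $w\in\Sym_k\times\Sym_{n-k}$. Now condition on the lower $n-k$ curves and use (b).
\end{proof}

Under a $w$-bridge the mean of the coordinates is a Brownian bridge, independent of their differences, because the chamber and its walls are invariant under translation by $(1,\dots,1)$. In particular, adding a common affine function to all coordinates maps $w$-bridges to $w$-bridges. So the ensembles $\fh^T$ have the contact Gibbs property with diffusion coefficient $2$.

Given $x_0<\dots<x_r$ and $k_1,\dots,k_r$, we say that there is a \emph{double crossing} if all the events $E_{k_j}[x_{j-1},x_j]$ hold, and two strands which stay among the top $k_j$ curves on each $[x_{j-1},x_j]$ change order at least twice along $x_0,\dots,x_r$. This is a condition on the $r$ permutations.

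\begin{lem}\label{lem:closed}
Let $\fh^{(m)}$ have the contact Gibbs property and converge in law, locally uniformly, to an ensemble $\fh$ which satisfies (G1). Then $\fh$ has the contact Gibbs property. If double crossings have probability zero for each $\fh^{(m)}$, the same is true for $\fh$.
\end{lem}

\begin{proof}
Fix $k,a,b$ and regard $E=E_k[a,b]$ as an open set of ensembles. Let $w_m$ be the permutation of the top $k$ curves of $\fh^{(m)}$ on $E$, and a symbol $\dagger$ off $E$. Along a subsequence, $(\fh^{(m)},w_m)\to(\fh,w_\infty)$ in law. Since $E$ is open, $w_\infty\ne\dagger$ almost surely on $\{\fh\in E\}$.

Fix $w\in\Sym_k$. Obtain $\tilde\fh^{(m)}$ from $\fh^{(m)}$ by replacing the top $k$ curves on $[a,b]$ with a fresh, unconditioned $w$-bridge between the same endpoints, and define $\tilde\fh$ likewise. By (G2), the law of $(\fh^{(m)},\tilde\fh^{(m)})$, restricted to $\{w_m=w\}$ and to $E\times E$, is symmetric. By (G1) and Lemma \ref{lem:bridge}(a), $(\fh^{(m)},\tilde\fh^{(m)},w_m)$ converges to $(\fh,\tilde\fh,w_\infty)$. Testing against bounded continuous functions which vanish outside $E\times E$, we see that the symmetry holds in the limit.

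Condition on $\fh$ outside $\{1,\dots,k\}\times(a,b)$. Let $\sigma$ be the conditional law of the top $k$ curves, restricted to $E\cap\{w_\infty=w\}$, and let $\nu$ be the $w$-bridge restricted to $E$. The symmetry says that $\sigma\times\nu=\nu\times\sigma$. Moreover $\nu\ne0$, since the endpoints lie above $\fh_{k+1}$, the density in \eqref{eq:Q} is positive, and non-intersecting bridges have full support among ordered paths with their endpoints. Hence $\sigma$ is a multiple of $\nu$. In particular, on $E$ the top $k$ curves form a reduced path with permutation $w_\infty$, and (G2) follows.

For the last claim take a joint subsequential limit of the $r$ permutations. A tuple of permutations which has probability zero for every $m$ has probability zero in the limit.
\end{proof}

\begin{lem}\label{lem:distinct}
For every $\ff$, $k$ and $x$, almost surely $\fh_k(x)\ne\fh_{k+1}(x)$.
\end{lem}

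\begin{proof}
We may take $x=0$. Let $F^R_j$ be the supremum defining $F_j(0)$, restricted to $[-R,R]^j$. It equals $F_j(0)$ for large $R$, so it suffices to show that $F^R_{k+1}+F^R_{k-1}\ne2F_k^R$ almost surely whenever these are finite. Let $\cB$ be as in (S3). Condition on $\cB_1,\dots,\cB_k$ and on the increments of $\cB_{k+1}$, all on $[-R,R]$. This determines $F_{k-1}^R$, $F_k^R$ and $F_{k+1}^R-\cB_{k+1}(0)$. By the Brownian Gibbs property on $[-R-1,R+1]$, the conditional law of $\cB_{k+1}(0)$ has a density.
\end{proof}

\begin{lem}\label{lem:down}
For every $K$, almost surely $\sup_{|x|\le K}F_k(x)/k\to-\infty$ as $k\to\infty$.
\end{lem}

\begin{proof}
Let $|x|\le K$ throughout and fix $A>0$. By (S1), $\ff(y)+\cS(y;x)$ is bounded above, and it is below $-A$ for $|y|$ larger than some integer $R$. By (S2), for $|y|\le R$,
\[\cS(y^m;x)\le\cS(y^m;K)+\cS((-R)^m;x)-\cS((-R)^m;K).\]
By (S3) and (S4), each of the three values of $\cS$ on the right is $-(c+o(1))m^{5/3}$, uniformly and with the same $c>0$. So we may fix $m$, and then by continuity $\eta>0$, such that $\sum_i\ff(y_i)+\cS(\by;x)\le-Am$ for all $\by\in[-R,R]^m$ of diameter at most $\eta$.

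Any $k$ points can be split into points outside $[-R,R]$, groups of $m$ points as above, and at most $m(2R/\eta+1)$ others. By subadditivity, $\limsup_k\sup_xF_k(x)/k\le-A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gibbs}]
For Lipschitz $\ff$, Theorem \ref{thm:edge} shows that the curves are ordered, and Lemma \ref{lem:distinct} gives (G1). By Theorem \ref{thm:pitman} and Lemmas \ref{lem:bridge} and \ref{lem:closed}, $\fh$ has the contact Gibbs property and double crossings have probability zero.

For general $\ff$, the Lipschitz functions $\sup_z\{\ff(z)-L|y-z|\}$ decrease to $\ff$ as $L\to\infty$, under a common linear upper bound. For $|x|\le K$ the corresponding suprema \eqref{eq:h} are attained in a common compact set. By upper semicontinuity they decrease to $F_k(x)$, and by Dini's theorem they do so uniformly. A second application of Lemmas \ref{lem:distinct} and \ref{lem:closed} gives the same conclusions for $\ff$.

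Since $\fh_k\le F_k/k$, Lemma \ref{lem:down} shows that almost surely, for every $(k,x)$, there is $m\ge k$ with $\fh_m(x)>\fh_{m+1}(x)$. Then $E_m[a,b]$ holds for some rational $a<x<b$, and the top $m$ curves form a reduced path there. This excludes triple points and accumulation of contacts. If two strands met twice, then by compactness and subdivision there would be a double crossing along some rational $x_0<\dots<x_r$. There are countably many such events, each of probability zero.
\end{proof}

\section{GOE statistics and contacts for flat data}\label{sec:flat}

\subsection{The one-point marginal}
For $k\le n$ define
\[H_k=\sup_{z_1\le\dots\le z_k\le0}\Big\{B[(\bz,n)\to(0,1)^k]+\sum_iz_i\Big\},\qquad H_0=0.\]

\begin{prop}\label{prop:LOE}
The vector $(H_k-H_{k-1})_{k\le n}$ has density proportional to $\Delta(\lambda)e^{-2\sum\lambda_i}$ on $\{\lambda_1>\dots>\lambda_n>0\}$.
\end{prop}

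This is the law of the eigenvalues of $\frac14ZZ^{\sf T}$, where $Z$ is an $n\times(n+1)$ matrix of independent real standard Gaussians. The law of $H_1$ was found in \cite{NR}, and \cite{FW} related it to point-to-line last passage percolation with exponential weights.

\begin{proof}
Let $f_j(s)=B_j(s)-s$ for $s\ge0$ and $j\le n$. Let $H_k(t)$ be the maximum of $f[(\bz,n)\to(t,1)^k]$ over $0\le z_1\le\dots\le z_k\le t$. Then $(H_k(t))_k\to(H_k)_k$ in law as $t\to\infty$.

\emph{Step 1: reflection.} Add the lines $f_{2n+1-j}=-f_j$. For an $n$-element set $S\subset\{1,\dots,2n\}$, let $\Phi^f_t(S)$ be the maximal weight of $n$ disjoint paths from the lines $n+1,\dots,2n$ at time $0$ to the lines $S$ at time $t$. Let $S_k=\{1,\dots,k\}\cup\{n+1,\dots,2n-k\}$. We claim that
\begin{equation}\label{eq:fold}
2H_k(t)=\Phi_t^f(S_k)-\Phi^f_t(S_0).
\end{equation}
Identify the sets $S$ with Young diagrams in an $n\times n$ square, so that $S_0$ is empty and a jump adds a box. A family of paths becomes a growing diagram. Its weight minus $\Phi_t^f(S_0)$ is a sum over boxes, in which a jump from line $i+1$ to line $i$ at time $s$ contributes $\alpha_i(f(t)-f(s))$. Since $\alpha_i(f)=\alpha_{2n-i}(f)$, this sum is invariant under transposition, as is the diagram $S_k$. Replacing an optimal growing diagram and its transpose by their union and intersection preserves the total weight. So there is a symmetric optimizer.

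In a symmetric family, line $j$ is occupied exactly when line $2n+1-j$ is not. Such a family amounts to $k$ disjoint paths in the top $n$ lines, entering at arbitrary times, and its weight minus $\Phi^f_t(S_0)$ is twice theirs. This proves \eqref{eq:fold}.

\emph{Step 2: one transform.} The transform $P_i$ preserves all last passage values of disjoint paths from line $i+1$ to line $i$ \cite[Proposition 4.1]{DOV}. Cutting paths where they enter and leave these two lines, we get $\Phi_t^f(S)=\Phi_t^{P_if}(S)$ unless $i+1\in S$ and $i\notin S$. In that case let $S^+$ be $S$ with $i+1$ replaced by $i$, and let $q$ be the queue \eqref{eq:q}. Then
\begin{equation}\label{eq:one}
\Phi_t^f(S)=\max\big\{\Phi_t^{P_if}(S),\ \Phi_t^{P_if}(S^+)-q(t)\big\}.
\end{equation}
To see this, continue $f$ on $[t,t+1]$ by letting $f_{i+1}$ increase by a large amount $A$, with the other lines constant. A family which ends at $S^+$ and uses line $i+1$ after time $t$ has its diagram at time $t$ contained in $S$. Hence $\Phi^f_{t+1}(S^+)=\Phi_t^f(S)+A$. In $P_if$, line $i+1$ first increases by $q(t)$, and then line $i$ increases by $A-q(t)$. By the same observation, $\Phi_{t+1}^{P_if}(S^+)$ is $A$ plus the right side of \eqref{eq:one}. The two values at $S^+$ agree, which proves \eqref{eq:one}. This step applies to any continuous $f$ started at the origin.

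\emph{Step 3: an array of queues.} For each cell $(a,b)\in\{1,\dots,n\}^2$ apply $P_{n+a-b}$, in order of increasing $a+b$. Call the queues $q_{ab}$ and the final path $g$. Transforms with the same $a+b$ commute, and together they preserve the antisymmetry of the lines. So $q_{ab}=q_{ba}$. Each transform replaces $(f_i,f_{i+1})$ by $(f_{i+1}+q,f_i-q)$, and therefore
\begin{equation}\label{eq:wire}
g_a=f_{n+a}+\sum_bq_{ab},\qquad g_{2n+1-a}=-g_a\qquad(a\le n).
\end{equation}
On the top $n$ lines, the pair of cells $(a,b)$, $(b,a)$ with $a\ne b$ acts as $P_{n-|a-b|}$. A diagonal cell acts in the same way with the vector $e_n$ and the function $2f_n$ in place of $\alpha_i$, and the proof of Lemma \ref{lem:burke} applies to it unchanged.

Allow any symmetric non-negative array $q(0)$, and let $\beta,\gamma$ be the increments of the top $n$ lines of $f,g$. Then $(q(0),\beta)\mapsto(q(t),\gamma)$ preserves the product of Lebesgue and Wiener measures. The identity \eqref{eq:wire} holds for increments, so
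\[-\sum_{a,b}q_{ab}(0)-\sum_a\beta_a(t)=-\sum_{a,b}q_{ab}(t)+\sum_a\gamma_a(t).\]
By the Cameron--Martin formula, the probability measure $\pi$ on symmetric non-negative arrays with density proportional to $\exp(-\sum_{a,b}q_{ab})$ is stationary when $\beta$ has drift $-1$.

The transforms are Lipschitz and commute with scaling, and if $B=0$ and $q(0)=0$ all queues stay empty. By the law of large numbers, $q(t)=o(t)$ almost surely for any $q(0)$. So the path driving each queue is $-2t+o(t)$, and each queue is empty at arbitrarily large times. Two copies of a queue driven by the same increments merge when the larger one empties. By induction over the cells, the array started from zero eventually coincides with a stationary one. Thus $q(t)\to\pi$ in law.

\emph{Step 4: conclusion.} By \eqref{eq:wire}, the top $n$ lines of $g$ have asymptotic slope $1$ and the others have slope $-1$. Hence $\Phi^g_t(S)\le\Phi_t^g(S_n)-2t+o(t)$ for $S\ne S_n$. Iterating Step 2 we find, for large $t$,
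\[\Phi_t^f(S_k)=\Phi_t^g(S_n)-\min_J\sum_{(a,b)\in J}q_{ab}(t),\]
where $J$ ranges over the sets of cells whose jumps, performed in order, take $S_k$ to $S_n$.

Each of $n-k$ paths has to make $n-k$ jumps. The $b$th jump of the $a$th path uses a cell $(a+d_{ab},b+d_{ab})$, and the constraint is that $d$ takes values in $\{0,\dots,k\}$ and is non-decreasing in both indices. The complement of $J$ consists of the $k$ level lines of $d$, shifted apart along the diagonal, and two fixed corner triangles. By this standard bijection (see \cite{Kre}), the complements are exactly the unions of $k$ disjoint lattice paths with steps $(1,0)$ and $(0,-1)$ from $(1,n-k+r)$ to $(n,r)$, $1\le r\le k$. Let $L_k(q)$ be the maximal sum of $q$ over such a union. By \eqref{eq:fold}, $2H_k(t)=L_k(q(t))$ for large $t$.

The Burge correspondence maps symmetric arrays of non-negative integers bijectively to semistandard tableaux with entries at most $n$, and the shape is $\mu=(L_k-L_{k-1})_k$ \cite{Bur,BR}. The number of tableaux of shape $\mu$ is proportional to $\prod_{i<j}(\mu_i-\mu_j+j-i)$, and $\sum\mu_i=\sum q_{ab}$. Approximating $\pi$ by geometric weights, we conclude that under $\pi$ the shape has density proportional to $\Delta(\mu)e^{-\sum\mu_i}$.
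\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}(a)]
For $\ff=0$, the variables $T^{1/3}G_k^T(0)+kN$ of Section \ref{sec:edge} have the joint law of the $H_k$ with $n=N$. The ordered eigenvalues $\ell_k$ of $ZZ^{\sf T}$ satisfy $2^{-4/3}N^{-1/3}(\ell_k-4N)\to a_k$, jointly in law \cite{Sos}. Since $G_k^T(0)\to F_k(0)$, Proposition \ref{prop:LOE} gives the result at $x=0$, and stationarity gives it at every $x$.
\end{proof}

\subsection{The density of contacts}
Fix $k$ and let $g=\frac12(\fh_k-\fh_{k+1})$. We write $O(\delta^\infty)$ for a quantity smaller than every power of $\delta$ as $\delta\to0$.

\begin{lem}\label{lem:prelim}
Let $\ff=0$.
\begin{enumerate}[label=(\alph*)]
\item For each $j$, the oscillation of $\fh_j$ on $[0,\delta]$ exceeds $\delta^{2/5}$ with probability $O(\delta^\infty)$.
\item The ratio $\ep^{-2}\pp(g(0)<\ep)$ has a finite limit as $\ep\to0$, and $\ee[1/g(0)]<\infty$. For $j\le k+1$, $j\ne k$, we have $\pp(g(0)<\ep,\ \alpha_j(\fh(0))\le\eta)\le C\ep^2\eta$.
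\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $R=\delta^{-1/2}$. We have $F_j(x)\ge\cS(0^j;x)$, whose minimum over $[0,1]$ has all moments. So by (S1) and (S2), outside an event of probability $O(\delta^\infty)$, all maximizers in \eqref{eq:h} for $x\in[0,1]$ lie in $[-R,R]^j$. By (S2), the increments of $F_j$ then lie between those of $\cS((-R)^j;\cdot)$ and $\cS(R^j;\cdot)$. On $[0,\delta]$ the parabola contributes $O(\delta^{1/2})$ to these, and (S4) bounds the rest.

(b) The density in Proposition \ref{prop:LOE}, divided by $\alpha_k(\lambda)$, is log-concave. Log-concavity is preserved by taking marginals and by vague limits in the open chamber. The law of $(\fh_j(0))_{j\le k+2}$ is absolutely continuous by Theorem \ref{thm:flat}(a), so it has a density $\alpha_k\psi$ with $\psi$ log-concave. A level set $\{\psi>c\}$ with $c>0$ and non-empty interior must be bounded. Otherwise it would contain a half-infinite cylinder on which $\alpha_k$ is bounded away from zero, contradicting $\int\alpha_k\psi=1$. So $\psi$ is bounded and decays exponentially, and its marginals in $\alpha_k$ and in $(\alpha_k,\alpha_j)$ are bounded and log-concave. The first of these has a limit at $0+$, and all three claims follow.
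\end{proof}

\begin{lem}\label{lem:occ}
Consider a $w$-bridge of two curves on $[0,\delta]$ with diffusion coefficient $2$, whose half-difference goes from $u$ to $v$, with $0<u,v\le1$. Let $\ep=\delta^2$. Uniformly in $u$ and $v$, the expected time which the half-difference spends below $\ep$ is
\[2\ep^2(1+O(\delta))\mathbf 1_{w\ne e}+O\big(\ep^3(u^{-1}+v^{-1})\big).\]
\end{lem}

\begin{proof}
The half-difference has diffusion coefficient $1$. Let $\phi_s(u)=u(2\pi s^3)^{-1/2}e^{-u^2/2s}$. The convolution in time of $\phi(u)$ and $\phi(v)$ is $\phi(u+v)$, and the heat kernel killed at zero is $\bar p_s(u,v)=\int_{|u-v|}^{u+v}\phi_s$. By \eqref{eq:Q}, the expected occupation density at level $r$ is
\[\frac1{\bar p_\delta(u,v)}\int_{|u-r|}^{u+r}\int_{|v-r|}^{v+r}\phi_\delta(u'+v')\,dv'\,du'\]
if $w=e$, and otherwise it is
\[\frac1{\phi_\delta(u+v)}\Big[\int_{|u-r|}^{u+r}\phi_\delta(u'+r+v)\,du'+\int_{|v-r|}^{v+r}\phi_\delta(u+r+v')\,dv'\Big].\]
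For $r\le\ep$ all arguments of $\phi_\delta$ are within $2r$ of $u+v$, so their Gaussian factors agree up to $1+O(\delta)$. Also $\bar p_\delta(u,v)\ge\frac{2uv}{u+v}\phi_\delta(u+v)$. Thus the first density is at most
\[C\min(u,r)\min(v,r)\frac{u+v+2r}{uv}=O\big(r^2(u^{-1}+v^{-1})\big).\]
In the second, the first integral contributes
\[2\min(u,r)\big(1+O(r/u)\big)\big(1+O(\delta)\big)=2r(1+O(\delta))+O(r^2/u),\]
and the other is symmetric. Integrate over $r\in[0,\ep]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}(b)]
On $E_k[-L,L]$, condition as in (G2) and also on the differences between the top $k$ curves. Then $F_k$ is a Brownian bridge conditioned to stay above a given function, so it dominates a free bridge. Hence $F_k(0)-\frac12(F_k(-L)+F_k(L))>\sqrt L$ with conditional probability at least some $c>0$ independent of $L$. By stationarity this variable is tight in $L$, so $\pp(E_k[-L,L])\to0$. By stationarity again, every half-line contains a contact almost surely. In particular $\rho_k>0$.

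Let $\ep=\delta^2$. Let $V$ be the measure of $\{x\in[0,\delta]:g(x)<\ep\}$, and let $\Gamma$ be the event that $g$ vanishes somewhere in $[0,\delta]$. Define
\begin{align*}
A&=\{g(0)\le\tfrac12,\text{ and }\alpha_j(\fh(0))>\delta^{1/3}\text{ for all }j\le k+1,\ j\ne k\},\\
U&=\{\text{each of }\fh_1,\dots,\fh_{k+2}\text{ oscillates by at most }\delta^{2/5}\text{ on }[0,\delta]\}.
\end{align*}
By Lemma \ref{lem:prelim} and stationarity, $\pp(U^c)=O(\delta^\infty)$ and $\ee[V;A^c]=O(\delta^{4/3}\ep^2)$.

Let $E'$ be the event that $E_{k+1}[0,\delta]$ holds with permutation $e$ or $s_k$. For small $\delta$ it contains $A\cap U$. Condition on $E'$, on the permutation, and on the ensemble outside $\{k,k+1\}\times(0,\delta)$. By (G2) and Lemma \ref{lem:bridge}(b), the pair $(\fh_k,\fh_{k+1})$ is then a bridge of two curves, conditioned to avoid its neighbours.

Let $A'\subset A$ be the set of conditioning data for which $A\cap U$ has positive conditional probability. It contains $A\cap U$ almost surely. On $A'$ the neighbours start at distance at least $\delta^{1/3}$ and move by at most $\delta^{2/5}$. The two endpoints of each curve of the pair differ by at most $\delta^{2/5}$, and $g(0)\le\delta^{2/5}$ if there is a contact. The unconditioned pair consists of a Brownian bridge for the mean, and one or two three-dimensional Bessel bridges for the half-difference. So on $A'$ it avoids its neighbours with probability $1-O(\delta^\infty)$. Lemma \ref{lem:occ} and $\ee[1/g(0)]<\infty$ now give
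\begin{equation}\label{eq:balance}
\delta\,\pp(g(0)<\ep)=\ee V=2\ep^2(1+O(\delta))\,\pp(A\cap\Gamma)+o(\delta\ep^2).
\end{equation}

Take $\delta=1/m$. Then $\delta^{-1}\pp(A\cap\Gamma)$ is the expected number of intervals $[j\delta,(j+1)\delta]\subset[0,1]$ for which the translate of $A\cap\Gamma$ holds. This number is at most the number of zeros of $g$ in $[0,1]$. By Theorem \ref{thm:gibbs} there are finitely many zeros, and at each of them the other gaps are positive, because the curves locally form a reduced path. So the two numbers agree for large $m$, and Fatou's lemma gives $\delta^{-1}\pp(A\cap\Gamma)\to\rho_k$. By \eqref{eq:balance} and Lemma \ref{lem:prelim}(b),
\[\rho_k=\lim_{\ep\to0}\frac{\pp(g(0)<\ep)}{2\ep^2}<\infty.\]
Since $g(0)$ has the law of $2^{-5/3}(a_k-a_{k+1})$, this is \eqref{eq:rho}.
\end{proof}

\end{document}
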